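\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\BV}{\Delta^{\mathrm{BV}}}
\newcommand{\hF}{\widehat{\mathrm{F}}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\CFT}{\mathrm{CFT}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\ga}{\gamma}
\newcommand{\norm}[1]{\lVert #1 \rVert}
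\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\begin{document}

\begin{center}
{\LARGE \bf Hilbert spaces from BV complexes:\\[1mm]
Conformal Laplacian and the global Markov property of $P(\phi)_2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\textbf{\large Abstract}
\end{center}

We construct Hilbert spaces of axiomatic quantum field theory as the zeroth cohomology of BV complexes completed in $L^2$. For the conformal Laplacian in dimension $d\geq 3$, the unit disk gives the Hilbert Fock space. For the interacting $P(\phi)_2$ models on the plane, the half-plane gives the Osterwalder--Schrader Hilbert space. This holds for every semibounded polynomial $P$, at every coupling, in the phases of largest and smallest magnetization, and so whenever the pressure is differentiable in the external field. The main step is a proof of the global Markov property of these measures. In particular, the vacuum is cyclic for the time-zero fields.

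\tableofcontents

\begin{center}
\textbf{\large Introduction}
\end{center}

In the framework of Costello and Gwilliam \cite{CG}, the observables of a quantum field theory on an open set $U$ are the cohomology of a BV complex. In degree zero, they are the functions of the field on $U$ modulo the Schwinger--Dyson equations. The axiomatic approach \cite{OS} is built on a Hilbert space instead. For the conformal Laplacian, Moriwaki \cite{Mo1} showed that the observables on the unit disk form a dense subspace of a Hilbert Fock space. He asked whether suitable function spaces and BV complexes produce the Hilbert spaces of axiomatic QFT themselves.

We answer this question for the conformal Laplacian and for the $P(\phi)_2$ models of constructive field theory \cite{Si,GJ}. Let $P$ be a nonconstant real polynomial that is bounded below, and let $A=-\pa_1^2-\pa_2^2+m^2$ with $m>0$. A $P(\phi)_2$ model is a Gibbs measure $\mu$ on $\mathcal S'(\R^2)$ for the action $\int \frac12\phi A\phi+\wick{P(\phi)}$. Let $\Si_U$ be the $\si$-algebra of the field on $U$. The BV differential is
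\begin{align}
\begin{split}
&\BV_P:\Sym\, \Cc(U)\otimes \Cc(U)\to L^2(\mu,\Si_U),\\
&\BV_P(F\otimes h)=\pa_hF-F\cdot\bigl(\phi(Ah)+\wick{P'(\phi)}(h)\bigr),
\end{split}
\label{eq_BV}
\end{align}
where $f\in \Cc(U)$ is identified with $\phi(f)$, and $\pa_h$ is the derivative in the direction $h$. We set
\begin{align}
\hF_P(U)=L^2(\mu,\Si_U)\big/\,\overline{\mathrm{Im}\,\BV_P}.
\label{eq_hF}
\end{align}

We call $\mu$ \emph{extreme} if its magnetization is a one-sided derivative of the pressure with respect to the external field (Definition~\ref{def_extreme}). The $\pm$ phases of Fr\"ohlich and Simon \cite{FS}, which exist for every $P$, are extreme. If the pressure is differentiable, then all regular Gibbs measures are extreme. We prove the following three results.
\begin{enumerate}
\item
Every extreme $\mu$ has the \emph{global Markov property}:
\[
\mu(F\mid \Si_{U^c})=\mu(F\mid\Si_{\pa U})\qquad (F\in L^1(\mu,\Si_U))
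\]
for half-planes $U$, and for all open sets with tame boundary (Theorem~\ref{thm_Markov}).
\item
Let $U$ be a half-plane, and let $\mu$ be extreme and reflection invariant. Then the closure of the BV coboundaries is exactly the null space of the Osterwalder--Schrader form. Hence $\hF_P(U)$ is the Hilbert space of the theory. The vacuum is cyclic for the time-zero fields (Theorem~\ref{thm_OS}).
\item
For the conformal Laplacian in dimension $d\geq3$, the same construction on the unit disk gives the Fock space $\widehat{\Sym}\,H_\CFT$ of \cite{Mo1} (Theorem~\ref{thm_CL}).
\end{enumerate}

No smallness of the coupling and no mass gap are assumed, so critical points and points of phase coexistence are included. We do not treat intermediate phases, which can occur when three or more phases coexist. Like \cite{Mo1}, we consider only cohomology in degree zero.

\vspace{3mm}
\begin{center}
{0.1. \bf BV cohomology and observables at infinity}
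\end{center}

An element of $\hF_P(U)$ can be represented by a function that does not change when the field is modified on a compact subset of $U$ (Proposition~\ref{prop_coker}). If $U$ is bounded, such a function depends only on the boundary values of the field. If $U$ is a half-plane, it may also depend on the field at infinity. Thus the homological problem for an interacting theory is to show that, once the field on $\pa U$ is given, the field at infinity carries no further information about $U$. This is a strong form of the global Markov property (Remark~\ref{rem_equiv}). It does not follow formally from the triviality of the tail $\si$-algebra, because intersections and joins of $\si$-algebras do not commute.

\vspace{3mm}
\begin{center}
{0.2. \bf Global Markov property}
\end{center}

The Markov property for half-spaces is the central axiom in Nelson's reconstruction of quantum fields \cite{Ne}. Its validity for $P(\phi)_2$ in infinite volume, and the related cyclicity of the time-zero fields, are problems that go back to the construction of these models; see \cite{Si}. On a lattice, the property can fail for extremal Gibbs states \cite{Is}. It holds for the maximal state of a monotone system, by an argument of F\"ollmer and Goldstein \cite{Fo,Go}; see \cite{BH} for unbounded spins.

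In the continuum, it was proved for trigonometric interactions by Albeverio and H{\o}egh-Krohn \cite{AH}, and for exponential interactions by Zegarli\'nski \cite{Ze}. Albeverio, H{\o}egh-Krohn and Zegarli\'nski \cite{AHZ} proved it for $\phi^4_2$ at weak coupling, and obtained uniqueness and extremality results beyond that regime. Barashkov and Gunaratnam \cite{BG} treat $\phi^4_3$ on a cylinder. To our knowledge, the case of $P(\phi)_2$ on the plane at general coupling has remained open.

\vspace{3mm}
\begin{center}
{0.3. \bf Boundary conditions and monotonicity}
\end{center}

We follow the outline of the lattice argument, which compares all boundary conditions with a largest one. In the continuum there is no largest one: the boundary values of the field are distributions, and no function dominates them.

We show that, on a square of side $L$, these boundary values can be replaced by those of a harmonic function defined at distance $\ep$ beyond the square, where $\ep$ is a \emph{power} of $1/L$. With high probability this function is bounded by an arbitrarily small power of $L$. A constant boundary condition of that size dominates it, and is too small to change the pressure. Convexity of the pressure then shows that the domination is asymptotically an equality. The combination of FKG order with continuity in the boundary data is due to \cite{AHZ}, and the use of the magnetization goes back to Lebowitz and Martin-L\"of \cite{LM}. We apply both conditionally on the field on $\pa U$.

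Section~\ref{sec_setting} fixes the setting. Section~\ref{sec_boundary} studies the dependence of finite-volume measures on boundary conditions. Section~\ref{sec_Markov} proves the global Markov property, and Section~\ref{sec_BV} computes the completed BV cohomology. Appendix~\ref{sec_app} collects the facts on Wick polynomials that we use.

\section{Analytic settings}\label{sec_setting}

In this section we recall the free field and Gibbs measures, following \cite{GRS1,Si,GJ}. All functions are real. We set $n=\deg P$, which is even, and $p=n^2$. A function is called \emph{harmonic} if it is annihilated by $A$. The letter $c$ denotes positive constants that may change from line to line.

\subsection{Dirichlet decomposition}

Let $C(|x-y|)$ be the kernel of $A^{-1}$. It is positive and decreasing, and
\[
C(r)\leq c\,(1+\log_+ r^{-1})\,e^{-mr}.
\]
Let $\ga$ be the centered Gaussian measure with covariance $A^{-1}$. The variable $\phi(f)$ is defined for $f\in H^{-1}(\R^2)$ and has variance $\norm{f}_{-1}^2=\av{f,A^{-1}f}$.

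For $U$ open, $\Si_U$ is generated by the $\phi(f)$ with $f\in\Cc(U)$. For $K$ closed, $\Si_K$ is generated by the $\phi(f)$ with $f\in H^{-1}$ compactly supported in $K$. We write $e_K$ for the orthogonal projection of $H^{-1}$ onto the distributions supported in $K$. All $\si$-algebras are completed by null sets.

Let $D$ be a bounded open set. The field
\[
\psi_D(f)=\phi(f-e_{D^c}f)
\]
is independent of $\Si_{D^c}$. Its covariance is the Dirichlet Green function $C_D$ of $A$, extended by zero, and we denote its law by $\ga_D$. On $D$, the difference $\phi-\psi_D$ is the harmonic function
\[
h_D(x)=\phi(\om_x^D).
\]
Here $\om_x^D$ is the harmonic measure for $A$, a positive measure on $\pa D$ of mass at most one. Its potential satisfies $(A^{-1}\om_x^D)(y)\leq C(|x-y|)$. Hence
\begin{align}
\si_D(x):=\norm{\om_x^D}_{-1}^2\leq C(\dist(x,\pa D)).
\label{eq_sigma}
\end{align}
We call $D$ \textbf{admissible} if $\si_D\in L^p(D)$.

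For $D$ admissible and $u\in L^p(D)$, set
\begin{align}
V_D(\psi,u)=\sum_{j=0}^n\int_D a_j(x)\wick{\psi(x)^j}dx,\qquad
a_j=\frac1{j!}\bigl(e^{-\si_D\pa^2/2}P^{(j)}\bigr)(u).
\label{eq_V}
\end{align}
The Wick powers are taken with respect to $C_D$. The coefficient $a_n$ is a positive constant, and each $a_j$ is a polynomial in $u$ and $\si_D$ that lies in $L^n(D)$. The binomial formula for Wick powers gives
\begin{align}
\int_D\wick{P(\phi)}dx=V_D(\psi_D,h_D),\qquad V_D(\psi+k,u)=V_D(\psi,u+k)
\label{eq_binomial}
\end{align}
for bounded $k\in H_0^1(D)$. On the left, the Wick powers refer to $\ga$.

Let $\rho_D^u$ be the probability density with respect to $\ga_D$ that is proportional to $e^{-V_D(\psi,u)}$. It exists by Proposition~\ref{prop_Nelson}. We write
\[
\av{X}_D^u=\int X(\psi)\,\rho_D^u\,d\ga_D,\qquad \nu_D^u(F)=\av{F(\psi+u)}_D^u .
\]

\subsection{Gibbs measures}

\begin{dfn}\label{def_Gibbs}
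A \textbf{regular Gibbs measure} is a translation invariant probability measure $\mu$ on $\mathcal S'(\R^2)$ with the following properties.
\begin{enumerate}
\item
For each open square $\La$, the restriction of $\mu$ to $\Si_\La$ has a density in $L^q(\ga)$ for some $q>1$.
\item
For each admissible $D$, the conditional law of $\psi_D$ given $\Si_{D^c}$ is $\rho_D^{h_D}\ga_D$.
\end{enumerate}
\end{dfn}

Condition (2) is the DLR equation. By (1), the local variables defined above make sense $\mu$-almost surely, and local Wick polynomials have all moments. The \textbf{magnetization} $M(\mu)$ is defined by $\mu(\phi(f))=M(\mu)\int f$.

The \textbf{pressure} in the external field $s\in\R$ is
\begin{align}
\alpha(s)=\lim_{L\to\infty}\frac1{|\La|}\log\int\exp\Bigl(-\int_\La\wick{P(\psi)-s\psi}dx\Bigr)d\ga_\La,\qquad \La=(-L,L)^2,
\label{eq_pressure}
\end{align}
with Wick powers taken with respect to $C_\La$. The limit exists, is finite, and agrees with the pressure for free boundary conditions \cite{GRS2}. The function $\alpha$ is convex, and we denote its one-sided derivatives by $\alpha'_\pm$.

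\begin{dfn}\label{def_extreme}
A regular Gibbs measure $\mu$ is \textbf{extreme} if $M(\mu)=\alpha_+'(0)$ or $M(\mu)=\alpha_-'(0)$.
\end{dfn}

\begin{rem}\label{rem_FS}
For every $P$, Fr\"ohlich and Simon \cite{FS} construct Euclidean invariant regular Gibbs measures $\mu^\pm$ with $M(\mu^\pm)=\alpha_\pm'(0)$. They are the limits of the states in external field $s$ as $s\to\pm0$, and they satisfy the Osterwalder--Schrader axioms with a unique vacuum. We use this result only as a source of examples.
\end{rem}

\begin{dfn}\label{def_tame}
An open set $U\subset\R^2$ is \textbf{tame} if there are $N,\theta>0$ such that the area of
\[
\{x\in U\cap(-L,L)^2\mid \dist(x,\pa U)<r\}
\]
is at most $NL^Nr^\theta$ for all $L\geq1$ and $0<r\leq1$.
\end{dfn}

Half-planes, sectors, strips and bounded Lipschitz domains are tame. If $U$ is tame and $\La\subset(-2L,2L)^2$ is a square, then \eqref{eq_sigma} shows that $U\cap\La$ is admissible, with
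\begin{align}
\norm{\si_{U\cap\La}}_p\leq cL^{c}.
\label{eq_tame}
\end{align}

\section{Dependence on boundary conditions}\label{sec_boundary}

In this section we study the measures $\nu_D^u$. Section~\ref{sec_stable} proves that they depend continuously on $u$, with a polynomial modulus. Section~\ref{sec_monotone} proves the comparison inequalities. Section~\ref{sec_pressure} shows that a slowly growing constant boundary condition does not raise the magnetization above $\alpha'_+(0)$.

By a \textbf{cylinder function} on $D$ we mean
\[
F=F_0(\phi(f_1),\dots,\phi(f_r)),\qquad 0\leq f_i\in\Cc(D),
\]
with $F_0$ Lipschitz. It is \textbf{increasing} if $F_0$ is nondecreasing in each variable.

\subsection{Stability}\label{sec_stable}

The densities $\rho_D^u$ can be exponentially large in the volume. Nevertheless, polynomial accuracy in $u$ is enough to control them.

\begin{lem}\label{lem_stable}
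There are constants $K$ and $R_0$, depending only on $P$ and $m$, with the following property. Let $R\geq R_0$, let $D$ be contained in a square of side $R$, and assume that
\[
\norm{\si_D}_p,\ \norm{u}_p,\ \norm{u'}_p\leq R,\qquad \norm{u-u'}_p\leq R^{-K}.
\]
Then, for every $X\in L^2(\ga_D)$,
\[
\bigl|\av{X}_D^u-\av{X}_D^{u'}\bigr|\leq R^{-1}\av{|X|}_D^u+e^{-R}\norm{X}_{L^2(\ga_D)}.
\]
\end{lem}

\begin{proof}
Let $V$ and $V'$ be $V_D(\psi,u)$ and $V_D(\psi,u')$ with the terms $j=0$ removed. They have mean zero, so $Z=\int e^{-V}d\ga_D$ and $Z'=\int e^{-V'}d\ga_D$ are at least $1$.

By H\"older's inequality, the coefficients in \eqref{eq_V} satisfy
\[
\norm{a_j}_n,\ \norm{a_j'}_n\leq R^c,\qquad \norm{a_j-a_j'}_2\leq R^{c-K},
\]
with $c$ independent of $K$. Propositions~\ref{prop_Nelson} and~\ref{prop_chaos} then give, with a larger $c$,
\[
\norm{e^{-V}}_4,\ \norm{e^{-V'}}_4\leq \exp(R^c),\qquad \norm{V-V'}_2\leq R^{c-K}.
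\]
Let $B=\{|V-V'|>1/(10R)\}$. By Proposition~\ref{prop_chaos},
\[
\ga_D(B)\leq c\exp\bigl(-R^{2(K-c-1)/n}/c\bigr).
\]
Hence, if $K$ and $R_0$ are large, the function $Y=1_B(e^{-V}+e^{-V'})$ satisfies $\norm{Y}_2\leq e^{-R}$.

We have $|e^{-V'}-e^{-V}|\leq e^{-V}/(5R)+Y$. Integrating gives $|Z'-Z|\leq Z/(4R)$. Therefore
\[
|\rho_D^{u'}-\rho_D^u|\leq R^{-1}\rho_D^u+Y,
\]
and the assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

In particular, if $F$ is a bounded cylinder function on $D$, then under the same assumptions
\begin{align}
|\nu_D^u(F)-\nu_D^{u'}(F)|\leq c_F/R,
\label{eq_stable}
\end{align}
where $c_F$ depends only on $F$. For fixed admissible $D$, we may take $R$ as large as we like. So the maps $u\mapsto\rho_D^u\in L^1(\ga_D)$ and $u\mapsto\nu_D^u(F)$ are continuous on $L^p(D)$.

\subsection{Monotonicity}\label{sec_monotone}

We call a function $\Phi(\psi)$ \textbf{monotone} if it is a limit in $\ga_D$-probability of uniformly bounded continuous functions of finitely many variables $\psi(f)$, $0\leq f\in\Cc(\R^2)$, that are nondecreasing in each variable.

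\begin{lem}\label{lem_monotone}
Let $D$ be admissible, let $u\in L^p(D)$, and let $k\geq0$ be bounded and harmonic in $D$. There are continuous functions $k_\la\in H_0^1(D)$, with $0\leq k_\la\leq k$ and $k_\la\to k$ pointwise in $D$ as $\la\to\infty$, such that
\begin{align}
\av{\Phi(\psi)}_D^u\leq\av{\Phi(\psi+k_\la)}_D^{u+k_\la}
\label{eq_shift}
\end{align}
for every monotone $\Phi$. Consequently $\nu_D^u(F)\leq\nu_D^{u+k}(F)$ for every increasing cylinder function $F$ on $D$.
\end{lem}

\begin{proof}
Let $A_D$ be $A$ with Dirichlet boundary conditions, and set $k_\la=\la(\la+A_D)^{-1}k$. The maximum principle gives $0\leq k_\la\leq k$. Since $k$ is continuous, $k_\la\to k$ pointwise. Moreover,
\[
A_Dk_\la=\la(k-k_\la)\geq0 .
\]
By the Cameron--Martin formula and \eqref{eq_binomial},
\[
\av{\Phi(\psi+k_\la)}_D^{u+k_\la}=\frac{\av{\Phi\, e^{\psi(A_Dk_\la)}}_D^u}{\av{e^{\psi(A_Dk_\la)}}_D^u}.
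\]
The truncations of $e^{\psi(A_Dk_\la)}$ are monotone, so \eqref{eq_shift} follows from the FKG inequality (Proposition~\ref{prop_FKG}).

For bounded $F$, take $\Phi=F(\psi+u)$ and let $\la\to\infty$, using $k_\la\to k$ in $L^p(D)$. The general case follows by truncation.
\end{proof}

Now let $\La$ be an open square, and let $U$ be an open set such that $D=U\cap\La$ is admissible. For $x\in D$, write
\[
\om_x^D=\om_x'+\om_x'',
\]
where $\om'_x$ is carried by $\pa U\cap\La$ and $\om''_x$ by $\pa\La$. Since $C\geq0$, both measures satisfy $\norm{\cdot}_{-1}^2\leq\si_D(x)$. For a field $\xi$, or a bounded measurable function $\xi$ on $\overline\La$, set
\[
\sI[\xi](x)=\xi(\om_x'),\qquad \sO[\xi](x)=\xi(\om''_x)\qquad(x\in D).
\]
If $\xi$ is a nonnegative bounded function, then $\sI[\xi]$ and $\sO[\xi]$ are nonnegative, bounded and harmonic in $D$. If $v$ is harmonic in $\La$ and continuous on $\overline\La$, then $v=\sI[v]+\sO[v]$ on $D$.

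On $D$ we have $\psi_\La=\psi_D+\sI[\psi_\La]$, with independent summands, and $\sI[\psi_\La]\in L^p(D)$ almost surely. The variance of $\sI[\psi_\La](x)$ is $\si_D(x)-\si_\La(x)$. By the binomial formula, the difference
\[
V_\La(\psi_\La,v)-V_D(\psi_D,\sI[\psi_\La]+v)
\]
is an integral over $\La\setminus D$, and is a function of $\psi_\La-\psi_D$. Hence, for a cylinder function $F$ on $D$,
\begin{align}
\nu_\La^v(F)=\av{g(\sI[\psi]+v)}_\La^v,\qquad\text{where } g(u):=\nu_D^u(F).
\label{eq_consistent}
\end{align}

The next proposition is the continuum form of the argument of F\"ollmer and Goldstein. It bounds the effect of raising the boundary values on $\pa\La$ while the field on $\pa U$ is kept fixed.

\begin{prop}\label{prop_compare}
Let $F=F_0(\phi(f_1),\dots,\phi(f_r))$ be a bounded increasing cylinder function on $D$, with $F_0$ being $1$-Lipschitz in each variable, and set $f=\sum_i f_i$. Let $v,w$ be harmonic in $\La$ and continuous on $\overline\La$, with $v\leq w$. Then
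\[
X_v(\psi):=g\bigl(\sI[\psi]+\sI[v]+\sO[w]\bigr)-g\bigl(\sI[\psi]+v\bigr)
\]
is nonnegative, and
\[
\av{X_v}_\La^v\leq\nu_\La^w(\phi(f))-\nu_\La^v(\phi(f)).
\]
\end{prop}

\begin{proof}
The two arguments of $g$ differ by $\sO[w-v]$, which is nonnegative, bounded and harmonic. So $X_v\geq0$ by Lemma~\ref{lem_monotone} on $D$.

We claim that
\[
\Phi(\psi)=g(\sI[\psi]+\sI[v]+\sO[w])
\]
is monotone. Let $\eta_\delta\geq0$ be a smooth even mollifier. For each $x$, the variance of $\sI[\psi*\eta_\delta](x)-\sI[\psi](x)$ is at most $\norm{\om'_x*\eta_\delta-\om'_x}_{-1}^2$. This tends to zero and is bounded by $4\si_D(x)$. Hence $\sI[\psi*\eta_\delta]\to\sI[\psi]$ in $L^p(D)$, in probability.

The smooth function $\psi*\eta_\delta$ is a uniform limit on $\overline\La$ of sums $\sum_i(\psi*\eta_\delta)(y_i)\chi_i$, where $(\chi_i)$ is a fine continuous partition of unity. By Lemmas~\ref{lem_stable} and~\ref{lem_monotone}, the function
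\[
(t_i)\mapsto g\Bigl(\sum_it_i\,\sI[\chi_i]+\sI[v]+\sO[w]\Bigr)
\]
is bounded, continuous and nondecreasing. Since $g$ is continuous on $L^p(D)$, the claim follows.

Apply \eqref{eq_shift} on $\La$, with $u=v$ and $k=w-v$. The measures $\om'_x$ are carried by the open square, so $\sI[k_\la]\to\sI[k]$ pointwise and boundedly. Letting $\la\to\infty$ and using \eqref{eq_consistent}, we obtain
\[
\av{\Phi}_\La^v\leq\av{g(\sI[\psi]+w)}_\La^w=\nu_\La^w(F).
\]
Using \eqref{eq_consistent} again gives $\av{X_v}_\La^v\leq\nu_\La^w(F)-\nu_\La^v(F)$. Finally, $\phi(f)-F$ is also an increasing cylinder function, so Lemma~\ref{lem_monotone} gives
\[
\nu_\La^w(F)-\nu_\La^v(F)\leq\nu_\La^w(\phi(f))-\nu_\La^v(\phi(f)).\qedhere
\]
\end{proof}

\subsection{Large constant boundary values}\label{sec_pressure}

For a square $\La$ of side $2L$, let $w_\La$ be the harmonic function in $\La$ with constant boundary value
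\begin{align}
H=L^{1/(2p)}.
\label{eq_H}
\end{align}

\begin{prop}\label{prop_pressure}
Let $0\leq f\in\Cc(\R^2)$. For large $L$ there are open squares $\La_L$ of side $2L$, containing $(-\sqrt L,\sqrt L)^2$, such that
\[
\limsup_{L\to\infty}\ \nu_{\La_L}^{w_{\La_L}}(\phi(f))\leq\alpha_+'(0)\int f .
\]
\end{prop}

\begin{proof}
We may assume $\int f=1$. Set $\La=(-L,L)^2$, $w=w_\La$, and
\[
\La'=(-L+\sqrt L,L-\sqrt L)^2,\qquad f_L(y)=\int_{\La'}f(y-x)\,dx .
\]
For large $L$, the function $f_L$ is supported in $\La$, takes values in $[0,1]$, and equals $1$ except on a subset of $\La$ of area $O(L^{3/2})$.

Fix $s\in\R$ and write
\[
V_\La(\psi,w)-s\,(\psi+w)(f_L)=V^s+W,
\]
where $V^s=\int_\La\wick{P(\psi)-s\psi}dx$ is the interaction in \eqref{eq_pressure}. Then $W=\sum_{j<n}\int_\La b_j\wick{\psi^j}dx$, with
\[
|b_j|\leq c\,(\si_\La+w)(1+\si_\La+w)^{n-1}+|s|\,(1-f_L).
\]
We have $0\leq w\leq cHe^{-\dist(x,\pa\La)/c}$. Together with \eqref{eq_sigma} and \eqref{eq_H}, this gives
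\[
\int_\La\bigl(|b_j|+|b_j|^n\bigr)=O(LH^{p}+L^{3/2})=O(L^{3/2}).
\]

Consider the convex functions
\[
q_L(t)=\frac1{|\La|}\log\int e^{-V^s-tW}d\ga_\La .
\]
We have $q_L(0)\to\alpha(s)$. By Proposition~\ref{prop_Nelson}, $\limsup_Lq_L(t)\leq c$ for every $t\in\R$, with $c$ independent of $t$. For $T>1$, convexity gives
\[
-\frac{q_L(-T)-q_L(0)}{T}\leq q_L(1)-q_L(0)\leq\frac{q_L(T)-q_L(0)}{T}.
\]
Letting $L\to\infty$ and then $T\to\infty$, we get $q_L(1)\to\alpha(s)$. Subtracting the same limit for $s=0$ gives
\[
\frac1{|\La|}\log\nu_\La^w\bigl(e^{s\phi(f_L)}\bigr)\longrightarrow\alpha(s)-\alpha(0).
\]
By Jensen's inequality, and letting $s\downarrow0$,
\[
\limsup_{L\to\infty}|\La|^{-1}\nu_\La^w(\phi(f_L))\leq\alpha'_+(0).
\]
Now $\nu_\La^w(\phi(f_L))$ is the integral over $x\in\La'$ of $\nu_{\La-x}^{w_{\La-x}}(\phi(f))$, and $|\La'|/|\La|\to1$. Take $\La_L=\La-x$ for a point $x$ at which the integrand does not exceed its average.
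\end{proof}

\section{Global Markov property}\label{sec_Markov}

In this section $\mu$ is a regular Gibbs measure and $U$ is a tame open set. Define
\[
\cT_U=\bigcap_{L>0}\Si_{(U\cap(-L,L)^2)^c}.
\]
This $\si$-algebra describes the field outside $U$ together with the field at infinity. We have $\Si_{\pa U}\subset\Si_{U^c}\subset\cT_U$.

\begin{thm}\label{thm_Markov}
Every regular Gibbs measure satisfies $\alpha'_-(0)\leq M(\mu)\leq\alpha'_+(0)$. If $\mu$ is extreme, then for every tame open set $U$ and every $F\in L^1(\mu,\Si_U)$,
\begin{align}
\mu(F\mid\cT_U)=\mu(F\mid\Si_{U^c})=\mu(F\mid\Si_{\pa U}).
\label{eq_Markov}
\end{align}
\end{thm}

We first regularize the boundary values, and then prove the theorem.

\subsection{Regularization of boundary values}

Let $\La\subset(-2L,2L)^2$ be a square of side $2L$, with $L\geq1$, and let $D=U\cap\La$. For $0<\ep<1/2$, let $\La^\ep$ be the square obtained by moving each side of $\La$ outwards by $\ep$. Set
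\[
v=h_{\La^\ep},\qquad \zeta=h_\La-v,\qquad \zeta'=\sI[\phi]-\sI[\psi_\La]-\sI[v].
\]
The function $v$ is harmonic near $\overline\La$. Both $v$ and $\zeta$ are $\Si_{\La^c}$-measurable. Since $h_D=\sI[\psi_\La]+h_\La$ on $D$, we have
\begin{align}
h_D=\sI[\psi_\La]+v+\zeta,\qquad \sI[\phi]=\sI[\psi_\La]+\sI[v]+\zeta' .
\label{eq_two}
\end{align}

\begin{lem}\label{lem_moments}
There are constants $c$ and $c_r$, independent of $L$, $\La$ and $\ep$, such that:
\begin{enumerate}
\item
$\mu\bigl(\norm{h_\La}_{L^p(\La)}^p+\norm{h_D}_{L^p(D)}^p+\norm{\sI[\phi]}_{L^p(D)}^p\bigr)\leq cL^c$;
\item
$\mu\bigl(\norm{\zeta}_{L^p(\La)}^p+\norm{\zeta'}_{L^p(D)}^p\bigr)\leq cL^c\ep^{1/4}$;
\item
$\mu\bigl(\sup_{\overline\La}|v|^r\bigr)\leq c_r\,L^2\ep^{-2}|\log\ep|^{r/2}$ for every $r\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Definition~\ref{def_Gibbs}(1), H\"older's inequality and translation invariance,
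\begin{align}
\norm{\phi(\xi)}_{L^r(\mu)}\leq c_r\norm{\xi}_{-1}
\label{eq_unit}
\end{align}
for $\xi\in H^{-1}$ supported in a square of side $3$. A smooth partition of unity then gives
\begin{align}
\norm{\phi(\xi)}_{L^r(\mu)}\leq c_rL^2\norm{\xi}_{-1}
\label{eq_crude}
\end{align}
for $\xi$ supported in $(-3L,3L)^2$. Assertion (1) follows from \eqref{eq_crude} and \eqref{eq_tame}.

For (2), \eqref{eq_crude} reduces us to estimating variances under $\ga$. The generalized field $\psi_{\La^\ep}-\psi_\La$ has covariance $C_{\La^\ep}-C_\La$, which is pointwise nonnegative. Its values on $\om_x^D$ and $\om'_x$ are $\zeta(x)$ and $\zeta'(x)$. Since $0\leq\om'_x\leq\om_x^D$, the variance of $\zeta'(x)$ is at most that of $\zeta(x)$, which is
\[
\tau(x)=\int C_{\La^\ep}(x,y)\,\om_x^\La(dy)\leq\si_\La(x).
\]
A point $y\in\pa\La$ has distance $\ep$ from a side of $\La^\ep$. Comparison with the massless Green function of the corresponding half-plane gives
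\[
C_{\La^\ep}(x,y)\leq\frac1{4\pi}\log\Bigl(1+\frac{4\ep\,(|x-y|+\ep)}{|x-y|^2}\Bigr).
\]
Hence $\tau(x)\leq\sqrt\ep$ if $\dist(x,\pa\La)\geq\sqrt\ep$. On the rest of $\La$ we use \eqref{eq_sigma}. This gives $\int_\La\tau^{p/2}\leq cL^2\ep^{1/4}$, and (2) follows.

For (3), let $x\in\La^{\ep/2}$, and split $\om=\om_x^{\La^\ep}$ into its restrictions $\om_Q$ to the half-open unit lattice squares $Q$. We have
\[
\norm{\om_Q}_{-1}^2\leq\int (A^{-1}\om)\,d\om_Q\leq C\bigl(\max(\ep/2,\dist(x,Q))\bigr).
\]
Since $C$ decays exponentially, summing \eqref{eq_unit} over $Q$ gives
\[
\norm{v(x)}_{L^r(\mu)}\leq c_r|\log\ep|^{1/2}.
\]
The function $|v|^r$ is subharmonic in the usual sense. Its value at a point of $\overline\La$ is therefore at most its average over the disk of radius $\ep/2$ about that point. So $\sup_{\overline\La}|v|^r\leq c\,\ep^{-2}\int_{\La^{\ep/2}}|v|^r$, which proves (3).
\end{proof}

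\subsection{Proof of Theorem~\ref{thm_Markov}}

Let $F=F_0(\phi(f_1),\dots,\phi(f_r))$ be a bounded increasing cylinder function on $U$, with $F_0$ being $1$-Lipschitz in each variable, and set $f=\sum_if_i$. Let $\La=\La_L$ be the squares of Proposition~\ref{prop_pressure} for this $f$. Set $w=w_\La$ and $D=U\cap\La$. For large $L$, the function $F$ is a cylinder function on $D$. With $g(u)=\nu_D^u(F)$, the DLR equation reads
\[
\mu(F\mid\Si_{D^c})=g(h_D).
\]
We compare this with
\[
G_L=g\bigl(\sI[\phi]+\sO[w]\bigr).
\]
The function $w$ is deterministic, and the measures $\om_x'$ are supported in $\pa U$. Hence $G_L$ is $\Si_{\pa U}$-measurable. We shall prove that
\begin{align}
\limsup_{L\to\infty}\ \mu\bigl(|g(h_D)-G_L|\bigr)\leq\bigl(\alpha_+'(0)-M(\mu)\bigr)\int f.
\label{eq_main}
\end{align}

\medskip
\noindent\emph{Step 1: choice of scales.}
By \eqref{eq_tame} and Lemma~\ref{lem_moments}(1), we can fix $N\geq3$ such that, with $R=L^N$, the $L^p$ norms of
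\[
\si_\La,\quad \si_D,\quad \sO[w],\quad h_\La,\quad h_D,\quad \sI[\phi]
\]
are all at most $R/4$ with probability tending to one. Let $K$ be as in Lemma~\ref{lem_stable}. By Lemma~\ref{lem_moments}(2), we can fix $N'$ such that, with $\ep=L^{-N'}$,
\[
\norm{\zeta}_p,\ \norm{\zeta'}_p\leq R^{-K}
\]
with probability tending to one. Finally, Lemma~\ref{lem_moments}(3) gives
\[
\mu\Bigl(\sup_{\overline\La}|v|>H\Bigr)\leq c_r\,L^{2+2N'-r/(2p)}(N'\log L)^{r/2},
\]
and this tends to zero when $r$ is large. Therefore the event
\[
E=\Bigl\{\norm{h_\La}_p\leq R/4,\quad \norm{\zeta}_p\leq R^{-K},\quad \sup_{\overline\La}|v|\leq H\Bigr\}\in\Si_{\La^c}
\]
satisfies $\mu(E)\to1$. On $E$ we have $v\leq w$, by the maximum principle.

\medskip
\noindent\emph{Step 2: removing the rough part of the boundary values.}
By \eqref{eq_two} and \eqref{eq_stable}, with probability tending to one,
\begin{align*}
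\bigl|g(h_D)-g(\sI[\psi_\La]+v)\bigr|&\leq c_F/R,\\
\bigl|G_L-g(\sI[\psi_\La]+\sI[v]+\sO[w])\bigr|&\leq c_F/R .
\end{align*}
Recall that $g$ is bounded, and that the function $X_v$ of Proposition~\ref{prop_compare} is nonnegative on $E$. Hence
\[
\mu\bigl(|g(h_D)-G_L|\bigr)=\mu\bigl(1_E\,X_v(\psi_\La)\bigr)+o(1).
\]
Now condition on $\Si_{\La^c}$. The DLR equation for $\La$, followed by Lemma~\ref{lem_stable} with $u=h_\La$ and $u'=v$, gives
\[
\mu\bigl(1_E\,X_v(\psi_\La)\bigr)=\mu\bigl(1_E\av{X_v}_\La^{h_\La}\bigr)=\mu\bigl(1_E\av{X_v}_\La^{v}\bigr)+o(1).
\]

\medskip
\noindent\emph{Step 3: comparison of magnetizations.}
By Step 2 and Proposition~\ref{prop_compare},
\begin{align}
\mu\bigl(|g(h_D)-G_L|\bigr)\leq\mu(E)\,\nu_\La^w(\phi(f))-\mu\bigl(1_E\,\nu_\La^v(\phi(f))\bigr)+o(1).
\label{eq_step3}
\end{align}
By Proposition~\ref{prop_pressure}, the first term on the right is at most $\alpha'_+(0)\int f+o(1)$.

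For the second term, apply Lemma~\ref{lem_stable} to $X=\psi(f)$. On $E$ it gives
\[
\bigl|\nu_\La^v(\phi(f))-\nu_\La^{h_\La}(\phi(f))\bigr|\leq R^{-1}\av{|\psi(f)|}_\La^{h_\La}+e^{-R}\norm{f}_{-1}+cR^{-K}.
\]
The $\mu$-expectation of $\av{|\psi(f)|}_\La^{h_\La}$ is $\mu(|\psi_\La(f)|)$, which is $O(L^2)=o(R)$ by \eqref{eq_crude}. Using the DLR equation once more,
\[
\mu\bigl(1_E\,\nu_\La^v(\phi(f))\bigr)=\mu\bigl(1_E\,\phi(f)\bigr)+o(1)\longrightarrow M(\mu)\int f .
\]
Substituting into \eqref{eq_step3} proves \eqref{eq_main}.

\medskip
\noindent\emph{Step 4: conclusion.}
The left side of \eqref{eq_main} is nonnegative, so $M(\mu)\leq\alpha'_+(0)$. Replacing $\phi$ by $-\phi$ and $P(t)$ by $P(-t)$ gives $M(\mu)\geq\alpha'_-(0)$. By the same symmetry, it suffices to prove \eqref{eq_Markov} when $M(\mu)=\alpha'_+(0)$.

In that case $g(h_D)-G_L\to0$ in $L^1(\mu)$. Since $\Si_{\pa U}\subset\cT_U\subset\Si_{D^c}$, conditioning on $\cT_U$ gives
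\[
\mu(F\mid\cT_U)-G_L\longrightarrow0\quad\text{in }L^1(\mu).
\]
Hence $\mu(F\mid\cT_U)$ is $\Si_{\pa U}$-measurable.

The nonnegative bounded increasing cylinder functions on $U$ are closed under products, contain the constants and generate $\Si_U$. Each is a multiple of a function of the kind just treated. By the monotone class theorem, $\mu(F\mid\cT_U)$ is $\Si_{\pa U}$-measurable for all $F\in L^1(\mu,\Si_U)$. Since $\Si_{\pa U}\subset\Si_{U^c}\subset\cT_U$, this is \eqref{eq_Markov}.
\qed

\medskip
A convex function is differentiable outside a countable set. Hence we have:

\begin{cor}\label{cor_generic}
For all but countably many $s\in\R$, every regular Gibbs measure for the polynomial $P(t)-st$ has the global Markov property \eqref{eq_Markov}. For every $P$, the measures $\mu^+$ and $\mu^-$ have this property.
\end{cor}

\section{BV cohomology and Hilbert spaces}\label{sec_BV}

In this section we compute the spaces \eqref{eq_hF}. Section~\ref{sec_coker} describes them for an arbitrary regular Gibbs measure. Section~\ref{sec_OS} combines this description with Theorem~\ref{thm_Markov}. Section~\ref{sec_CL} treats the conformal Laplacian.

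\subsection{Cokernel of the BV differential}\label{sec_coker}

The link between integration by parts and shift invariance is familiar from the theory of Dirichlet forms; see \cite{AKR}. We give a direct proof of the form that we need.

\begin{prop}\label{prop_coker}
Let $\mu$ be a regular Gibbs measure and let $U$ be tame. The orthogonal complement of $\mathrm{Im}\,\BV_P$ in $L^2(\mu,\Si_U)$ is $L^2(\mu,\Si_U\cap\cT_U)$.
\end{prop}

\begin{proof}
Let $D=U\cap(-L,L)^2$ and $h\in\Cc(D)$. Set
\[
\beta=\phi(Ah)+\wick{P'(\phi)}(h),\qquad \varrho_t=\exp\Bigl(-\int_0^t\beta(\phi+sh)\,ds\Bigr).
\]
The shift by $h$ acts on $\psi_D$ and fixes $\Si_{D^c}$. The DLR equation and the Cameron--Martin formula give
\begin{align}
\mu\bigl(\Phi(\phi+th)\,\varrho_t\bigr)=\mu(\Phi)\qquad(\Phi\in L^1(\mu)).
\label{eq_quasi}
\end{align}
Similarly, Gaussian integration by parts in $\psi_D$ gives $\mu(\pa_hF-\beta F\mid\Si_{D^c})=0$ for every polynomial $F$. Hence $L^2(\mu,\Si_U\cap\cT_U)$ is orthogonal to $\mathrm{Im}\,\BV_P$.

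Conversely, let $G\in L^2(\mu,\Si_U)$ be orthogonal to $\mathrm{Im}\,\BV_P$. Let $\Xi$ be the vector whose entries are $\phi(Ah)$, the variables $\wick{\phi^j}(h^l)$ with $j,l\geq1$ and $j+l\leq n$, and finitely many further variables $\phi(f_i)$ with $f_i\in\Cc(U)$. We claim that
\begin{align}
\mu\bigl(G\cdot(\pa_hF-\beta F)\bigr)=0
\label{eq_orth}
\end{align}
also holds for $F=\chi(\Xi)$, where $\chi$ is smooth with compact support.

To see this, replace the Wick powers in $\Xi$ by Riemann sums of Wick powers of a mollified field. This approximates $F$ and $\pa_hF$, in every $L^q(\ga)$, by smooth functions of finitely many $\phi(f)$ with polynomially bounded derivatives. The test functions $f$ lie in a fixed compact subset of $U$. Polynomials are dense in the Gaussian Sobolev spaces of finitely many variables. So there are polynomials $F_k$ with $F_k\to F$ and $\pa_hF_k\to\pa_hF$ in every $L^q(\ga)$, $q<\infty$. By Definition~\ref{def_Gibbs}(1), the convergence holds in $L^4(\mu)$. Since $\beta\in L^4(\mu)$, the claim follows.

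The shift $\phi\mapsto\phi+th$ acts on $\Xi$ by invertible affine maps, and $\log\varrho_t$ is an affine function of $\Xi$. Hence $F_t=F(\phi+th)\,\varrho_t$ is again a smooth compactly supported function of $\Xi$. Direct differentiation gives
\[
\frac{d}{dt}F_t=\pa_hF_t-\beta F_t .
\]
By \eqref{eq_orth}, $\mu(GF_t)$ is constant in $t$. By \eqref{eq_quasi}, this means that
\[
\mu\bigl(G(\phi-h)F\bigr)=\mu(GF).
\]
Both $G$ and $G(\phi-h)$ are $\Si_U$-measurable, and $\chi$ and the $f_i$ are arbitrary. Therefore $G(\phi-h)=G(\phi)$ almost surely.

The field is determined by $\psi_D$ and $\Si_{D^c}$. By the DLR equation, $\mu$ is equivalent to the product of $\ga_D$ with the restriction of $\mu$ to $\Si_{D^c}$. We have shown that $G$ is invariant under the shifts of $\psi_D$ by $\Cc(D)$, which is dense in the Cameron--Martin space $H_0^1(D)$. By the Gaussian zero-one law, $G$ does not depend on $\psi_D$. Thus $G$ is $\Si_{D^c}$-measurable for every $L$, that is, $\cT_U$-measurable.
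\end{proof}

Combining this with Theorem~\ref{thm_Markov}, we have:

\begin{cor}\label{cor_boundary}
If $\mu$ is extreme and $U$ is tame, conditional expectation induces a unitary isomorphism
\[
\hF_P(U)\cong L^2(\mu,\Si_U\cap\Si_{\pa U}).
\]
\end{cor}

\subsection{Osterwalder--Schrader Hilbert space}\label{sec_OS}

Let $U_+=\{(t,x)\in\R^2\mid t>0\}$ and $\Si_0=\Si_{\pa U_+}$. Let $\theta$ be the reflection $t\mapsto-t$, and assume that $\mu$ is $\theta$-invariant. The Osterwalder--Schrader Hilbert space $\mathcal H_{\mathrm{OS}}$ is the completion of $L^2(\mu,\Si_{U_+})$ modulo the null space of the form
\[
(F,F')_{\mathrm{OS}}=\mu(\theta F\cdot F').
\]
Translation by $t\geq0$ induces the semigroup $e^{-t\mathsf H}$ on it, where $\mathsf H$ is the Hamiltonian. When $\mu$ satisfies the Osterwalder--Schrader axioms, the complexification of $\mathcal H_{\mathrm{OS}}$ is the Hilbert space of the Wightman theory.

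\begin{thm}\label{thm_OS}
Let $\mu$ be an extreme, $\theta$-invariant regular Gibbs measure, for example $\mu^+$ or $\mu^-$.
\begin{enumerate}
\item
The null space of $(-,-)_{\mathrm{OS}}$ is $\overline{\mathrm{Im}\,\BV_P}$, and the identity of $L^2(\mu,\Si_{U_+})$ induces unitary isomorphisms
\[
\hF_P(U_+)\cong\mathcal H_{\mathrm{OS}}\cong L^2(\mu,\Si_0).
\]
\item
The self-embedding $(s,x)\mapsto(s+t,x)$ of $U_+$ acts on $\hF_P(U_+)$ as $e^{-t\mathsf H}$. On $L^2(\mu,\Si_0)$ this is a Markov semigroup.
\item
The vacuum is cyclic for the time-zero fields $\phi(\delta_0\otimes f)$, $f\in\Cc(\R)$. These fields generate a maximal abelian von Neumann algebra.
\end{enumerate}
\end{thm}

\begin{proof}
Every element of $H^{-1}$ supported on the line $t=0$ has the form $\delta_0\otimes f$ with $f\in H^{-1/2}(\R)$. Hence $\Si_0$ is generated by the time-zero fields, and $\theta$ acts trivially on it. Translations are continuous on $H^{-1}$, so \eqref{eq_crude} gives $\Si_0\subset\Si_{U_+}$.

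Let $E_0=\mu(\,\cdot\mid\Si_0)$. For $F,F'\in L^2(\mu,\Si_{U_+})$, the function $\theta F$ is $\Si_{U_+^c}$-measurable. By Theorem~\ref{thm_Markov},
\[
(F,F')_{\mathrm{OS}}=\mu(\theta F\cdot E_0F')=\mu(F\cdot E_0F')=\mu(E_0F\cdot E_0F').
\]
So the null space is $\ker E_0$, and $E_0$ identifies $\mathcal H_{\mathrm{OS}}$ with $L^2(\mu,\Si_0)$. By Corollary~\ref{cor_boundary}, $\ker E_0=\overline{\mathrm{Im}\,\BV_P}$, and $E_0$ also identifies $\hF_P(U_+)$ with $L^2(\mu,\Si_0)$. This proves (1).

Translation commutes with $\BV_P$, and both actions in (2) are induced by it. On $L^2(\mu,\Si_0)$ the action is translation followed by $E_0$, which preserves positivity and constants. This proves (2).

The vacuum is the function $1$, and the time-zero fields generate $L^\infty(\mu,\Si_0)$. This proves (3).
\end{proof}

\begin{rem}\label{rem_equiv}
Conversely, let $\mu$ be any regular Gibbs measure for which $E_0$ induces an isomorphism $\hF_P(U_+)\cong L^2(\mu,\Si_0)$. By Proposition~\ref{prop_coker}, $\Si_{U_+}\cap\cT_{U_+}=\Si_0$. For a bounded cylinder function $F$ on $U_+$, the reverse martingale theorem shows that $\mu(F\mid\cT_{U_+})$ is the limit of $\nu_D^{h_D}(F)$, where $D=U_+\cap(-L,L)^2$. These functions are $\Si_{U_+}$-measurable, so the limit is $\Si_0$-measurable. Hence the homological description is equivalent to \eqref{eq_Markov} for the half-plane.
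\end{rem}

\subsection{Conformal Laplacian}\label{sec_CL}

We return to the setting of \cite{Mo1}. Let $d\geq3$ and $\Delta=-\sum_i\pa_i^2$. Let $G_d$ be the Green function of $\Delta$ on $\R^d$, and let $\bD$ be the unit disk. Here harmonic means annihilated by $\Delta$. The space $\mathrm F_{\CL}(\bD)$ is the cokernel of
\[
\BV:\Sym\,\Cc(\bD)\otimes\Cc(\bD)\to\Sym\,\Cc(\bD),\qquad F\otimes h\mapsto\pa_hF-F\cdot\Delta h .
\]
Complete $\Sym\,\Cc(\bD)$ in the $L^2$ norm of the Gaussian measure with covariance $G_d$. Let $\hF_{\CL}(\bD)$ be the quotient of this completion by $\overline{\mathrm{Im}\,\BV}$.

Let $H_\CFT$ be the Hilbert space of harmonic functions $u=\sum_lu_l$ on $\bD$, with $u_l$ homogeneous of degree $l$, such that
\[
\norm{u}_\CFT^2=\sum_{l\geq0}\frac{2l+d-2}{d-2}\,\norm{u_l}^2_{L^2(S^{d-1})}<\infty .
\]
The measure on the sphere has total mass one. We identify $H_\CFT$ with its dual by this inner product, and write $\om_d$ for the volume of $S^{d-1}$.

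\begin{thm}\label{thm_CL}
There is a canonical unitary isomorphism $\hF_{\CL}(\bD)\cong\widehat{\Sym}\,H_\CFT$. The natural map $\mathrm F_{\CL}(\bD)\to\hF_{\CL}(\bD)$ is injective with dense image. Conformal embeddings $\bD\to\bD$ act on $\hF_{\CL}(\bD)$ by contractions, and conformal automorphisms act unitarily.
\end{thm}

\begin{proof}
Let $\mathcal K$ be the completion of $\Cc(\bD)$ for the norm $\av{f,G_df}^{1/2}$, and let $\mathcal K_0$ be the closure of $\Delta\Cc(\bD)$ in it. Let $\pa_{G_d}$ be the operator that contracts two factors with $G_d$. Then $\exp(\pa_{G_d})$ is the inverse of Wick ordering, so it extends to a unitary map from the $L^2$ completion onto $\widehat{\Sym}\,\mathcal K$. It carries $\mathrm{Im}\,\BV$ onto the ideal generated by $\Delta\Cc(\bD)$; see \cite[Section 4.6.2]{CG} and \cite[Section 2.2]{Mo1}. Hence
\[
\hF_{\CL}(\bD)\cong\widehat{\Sym}\,(\mathcal K/\mathcal K_0).
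\]

By duality, the norm of $f$ in $\mathcal K/\mathcal K_0$ is the supremum of $\int fu$ over the functions $u\in\dot H^1(\R^d)$ that are harmonic in $\bD$ and satisfy $\int|\nabla u|^2\leq1$. Given $u=\sum_lu_l$ in $\bD$, the extension of least energy is $\sum_l|x|^{2-d-2l}u_l$ outside $\bD$. The total energy is then
\[
\om_d\sum_l\bigl(l+(l+d-2)\bigr)\norm{u_l}^2_{L^2(S^{d-1})}=(d-2)\,\om_d\,\norm{u}_\CFT^2 .
\]
Therefore the map that sends $f$ to the functional
\[
u\mapsto((d-2)\om_d)^{-1/2}\int fu
\]
is an isometry from $\mathcal K/\mathcal K_0$ into $H_\CFT$. Its range is dense, since these functionals separate harmonic functions. This gives the isomorphism.

By \cite[Section 3.1]{Mo1}, $\Cc(\bD)/\Delta\Cc(\bD)$ is the topological dual of the space of all harmonic functions on $\bD$. Harmonic polynomials are dense in that space, so this quotient injects into $H_\CFT$. Hence $\mathrm F_{\CL}(\bD)$ injects into the Fock space, and its image is dense by construction.

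Finally, a conformal embedding acts on $\Cc(\bD)$ preserving both the pairing $\av{f,G_df'}$ and the subspace $\Delta\Cc(\bD)$ \cite[Section 2.2]{Mo1}. It therefore induces a contraction of $\mathcal K/\mathcal K_0$, and of its Fock space. For an automorphism, the inverse is also a contraction, so the action is unitary.
\end{proof}

\appendix
\section{Remarks on Wick polynomials}\label{sec_app}

The results of this appendix are standard; see \cite{GRS1,Si,GJ}. We state them with the dependence on the coefficients that is used above. Throughout, $D\subset\R^2$ is a bounded open set and
\begin{align}
V=\sum_{j=1}^n\int_Da_j(x)\wick{\psi(x)^j}dx,
\label{eq_app_V}
\end{align}
with Wick powers taken with respect to $C_D$.

\begin{prop}\label{prop_chaos}
With $c$ depending only on $n$ and $m$,
\[
\norm{V}_{L^2(\ga_D)}\leq c\sum_j\norm{a_j}_2,\qquad
\ga_D\bigl(|V|>t\norm{V}_{L^2(\ga_D)}\bigr)\leq c\,e^{-t^{2/n}/c}.
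\]
\end{prop}

The first inequality holds because $0\leq C_D\leq C$ and all powers of $C$ are integrable. The second is a consequence of Nelson's hypercontractive estimate $\norm{V}_q\leq(q-1)^{n/2}\norm{V}_2$.

\begin{prop}\label{prop_Nelson}
Suppose that $a_n$ is a positive constant and $a_j\in L^n(D)$ for $j<n$. Let $N(D)$ be the number of unit lattice squares that meet $D$. With $c$ depending only on $a_n$, $n$ and $m$,
\[
\log\int e^{-V}d\ga_D\leq c\Bigl(N(D)+\sum_{j<n}\int_D|a_j|^n\Bigr).
\]
\end{prop}

\begin{proof}
The polynomial $V$ is the conditional expectation, given $\psi_D$, of the polynomial in $\phi$ with the same coefficients. By Jensen's inequality, we may replace $\psi$ and $\ga_D$ by $\phi$ and $\ga$.

The checkerboard estimate \cite{GRS1} states that there is $b=b(m)<\infty$ such that
\[
\int\prod_QF_Q\,d\ga\leq\prod_Q\norm{F_Q}_{L^b(\ga)}
\]
whenever the $Q$ are distinct closed unit lattice squares and $F_Q\geq0$ is $\Si_Q$-measurable. So it suffices to bound $\int e^{-bV_Q}d\ga$, where $V_Q$ is the part of $V$ in one such square.

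Set $B=1+\sum_{j<n}\int_{Q\cap D}|a_j|^n$. Let $V_{Q,\kappa}$ be $V_Q$ with an ultraviolet cutoff $\kappa\geq2$. The cutoff field has variance $O(\log\kappa)$, so Young's inequality gives
\[
V_{Q,\kappa}\geq-c\bigl((\log\kappa)^{n/2}+B\bigr).
\]
Moreover, $\norm{V_Q-V_{Q,\kappa}}_2\leq cB\kappa^{-\delta}$ for some $\delta>0$. For $\kappa\geq B^{2/\delta}$, hypercontractivity therefore gives
\[
\ga\bigl(V_Q<-c((\log\kappa)^{n/2}+B)-1\bigr)\leq c\exp(-\kappa^{\delta/n}/c).
\]
Integrating this tail bound yields $\int e^{-bV_Q}d\ga\leq e^{cB}$.
\end{proof}

\begin{prop}[FKG inequality]\label{prop_FKG}
Let $V$ be as in Proposition~\ref{prop_Nelson}. Under the probability measure proportional to $e^{-V}\ga_D$, any two monotone functions have nonnegative covariance.
\end{prop}

\begin{proof}
Suppose first that $D$ is the interior of a finite union of dyadic squares and that the coefficients are smooth. Then the inequality follows from the lattice approximation \cite{GRS1}, \cite[Chapters 4 and 9]{GJ}. The lattice Gaussian measure is ferromagnetic, and the lattice FKG inequality holds for arbitrary single-site weights.

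By Propositions~\ref{prop_chaos} and~\ref{prop_Nelson}, $e^{-V}\in L^2(\ga_D)$ depends continuously on the coefficients in $L^n(D)$. This removes the smoothness assumption.

For general $D$, take an exhaustion by sets $D_k$ of the above kind. The conditional expectation $V_k$ of $V$ given $\psi_{D_k}$ is the polynomial \eqref{eq_app_V} for $D_k$. We have $V_k\to V$ in $L^2$ and $\psi_{D_k}(f)\to\psi_D(f)$ in $L^2$. The functions $e^{-V_k}$ are bounded in $L^2$ by Jensen's inequality. Hence the inequality passes to the limit. It is also preserved under bounded limits in probability of the two functions.
\end{proof}

\end{document}
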